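# The limiting distribution of Hecke eigenvalue sums and character sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting distribution of $\sum_{m\le x}\lambda_f(m)$ over eigenforms of prime level $N$, and of $\sum_{m\le x}\chi(m)$ over characters modulo $N$, whenever $x\to\infty$ and $x=N^{o(1)}$. After division by $\sqrt x/(\log\log x)^{1/4}$, the limit is a Gaussian whose random variance is given by critical multiplicative chaos. We deduce asymptotic formulas for all positive moments below the second. For these moments we also show that the upper bounds of Hamdan, Leung and Wong are sharp outside the window $x=N^{1/2+o(1)}$.

## 1. Introduction

### 1.1. The two models

Let $\Omega$ be the space of sequences $(\theta_p)$ indexed by the primes. We equip it with a product measure $\mathbb P$ and a multiplicative function $X$ in one of two ways.

* **(U)** Each $\theta_p$ is uniform on $[0,2\pi]$, and $X(p^a)=e^{ia\theta_p}$.
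* **(ST)** Each $\theta_p$ has density $\frac2\pi\sin^2\theta$ on $[0,\pi]$, and $X(p^a)=\sin((a+1)\theta_p)/\sin\theta_p$.

In both models the $X(m)$ are orthonormal, and $X(m)X(m')$ is a nonnegative linear combination of the $X(d)$ with $d\le mm'$. Let $\mathcal N$ be an independent standard Gaussian, complex in (U) and real in (ST), with $\mathbb E|\mathcal N|^2=1$. Put
$$L_p(t)=\sum_{a\ge0}\frac{X(p^a)}{p^{a(1/2+it)}},\qquad M_n(t)=\prod_{\log p\le e^n}\Big(1-\frac1p\Big)|L_p(t)|^2 .$$
We shall prove that
$$V=\lim_{n\to\infty}\frac{\sqrt n}{2\pi}\int_{\mathbb R}\frac{M_n(t)}{1/4+t^2}\,dt$$
exists in probability and is almost surely positive and finite.

### 1.2. Previous results

References other than the source paper [HLW] are quoted from memory, and claims of novelty are to the best of my knowledge.

In model (U), Harper [H1] found the order of magnitude of $\mathbb E|\sum_{m\le x}X(m)|^{2q}$ for $q\le1$. Saksman and Webb [SW] constructed the associated critical chaos. Following work of Hardy, Gorodetsky and Wong [GW] found the limiting distribution of the random sum. In model (ST), [HLW] proves the upper bound for low moments and reports a matching lower bound of Xu and Zheng.

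For arithmetic families only bounds were known. Upper bounds are due to Harper [H2] for characters, to [HLW] for Hecke eigenvalues in the level aspect, and to Xu and Zheng in the weight aspect. I also recall a 2026 preprint of Harper [H3] proving matching lower bounds for character sums with $x\le N^{0.499}$, and announcing a longer range. For Hecke eigenvalues, [HLW] leaves the lower bound as an expectation.

### 1.3. New results

Let $\mathcal H_k(N)$ be an orthogonal basis of normalized Hecke eigenforms of fixed even weight $k$ and prime level $N$, with the harmonic probability measure, as in [HLW].

**Theorem 1.** *Let $N\to\infty$ through primes. Let $\Sigma(x)$ be either*

* *$\sum_{m\le x}\lambda_f(m)$ with $f\in\mathcal H_k(N)$, in which case we use model (ST), or*
* *$\sum_{m\le x}\chi(m)$ with $\chi$ uniform modulo $N$, in which case we use model (U).*

*Suppose that $L=\min(x,N/x)\to\infty$. Fix $0<q<1$ and $\varepsilon>0$.*

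*(a) If $x=N^{o(1)}$, then*
$$\frac{(\log\log x)^{1/4}}{\sqrt x}\,\Sigma(x)\ \longrightarrow\ \sqrt V\,\mathcal N\qquad\text{in distribution}.$$

*(b) If $L=N^{o(1)}$, then $(\log\log L)^{1/4}x^{-1/2}|\Sigma(x)|\to\sqrt V|\mathcal N|$ in distribution, and*
$$\mathbb E|\Sigma(x)|^{2q}\sim \mathbb E[V^q]\,\mathbb E|\mathcal N|^{2q}\,\Big(\frac{x}{\sqrt{\log\log L}}\Big)^q .$$

*(c) If $L\le N^{1/2-\varepsilon}$, then $\mathbb E|\Sigma(x)|^{2q}\asymp (x/\sqrt{\log\log L})^q$.*

*The same statements hold for $\Sigma(x)=x^{(1-k)/2}f(i/x)$, with $(1/4+t^2)^{-1}$ replaced by $(2\pi)^{-k}|\Gamma(k/2+it)|^2$ in the definition of $V$.*

I claim no novelty for (c) in the case of characters.

Theorem 1 comes from a universality theorem whose only hypothesis is approximate orthogonality. A probability measure $\nu$ on $\Omega$ is a **family of level $Q>1$** if
$$\big|\mathbb E_\nu[U\overline{U'}]-\mathbb E[U\overline{U'}]\big|\le \frac MQ\|U\|_2\|U'\|_2 \tag{1}$$
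whenever $M\le Q$ and $U,U'\in\operatorname{span}\{X(m):m\le M\}$. Norms of random variables refer to $\mathbb P$ unless stated otherwise. Here are some examples.

* The measure $\mathbb P$ has every level.
* For $f\in\mathcal H_k(N)$, write $\lambda_f(p)=2\cos\theta_p$ for $p\neq N$ (Deligne), and put $\theta_N=0$. Then (1) holds with $Q=c_kN/\log N$, by [HLW, Lemma 2.5].
* The characters modulo $N$, with $\theta_N=0$, have level $(N-1)/2$. So do the even characters and the odd characters separately. One may twist by any unimodular completely multiplicative function, such as Liouville's.
* The functions $m^{i\tau}$, with $\tau$ uniform in $[N,2N]$, have level $cN$, by the Montgomery–Vaughan mean value theorem.
* Eigenforms for $\mathrm{SL}_2(\mathbb Z)$ of large weight $k$ form a family of level $k/100$. Indeed, Petersson's formula gives $\mathbb E^h\lambda_f(m)\lambda_f(m')=\delta_{mm'}+O(e^{-k})$ for $mm'\le k^2/10^4$.

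Call $w:\mathbb R\to\mathbb C$ **admissible** if it is $C^1$ apart from finitely many jumps, is not almost everywhere zero, and satisfies $w(v)\ll e^{-c|v|}$ and $w'(v)\ll e^{C|v|}$ for some $c,C>0$. In model (ST) we also require $w$ to be real. Write $\widehat w(t)=\int w(v)e^{-itv}dv$, and put
$$S_x(w)=(\log\log x)^{1/4}\sum_{m\le x\log x}\frac{X(m)}{\sqrt m}\,w\Big(\log\frac xm\Big),\qquad V(w)=\lim_{n\to\infty}\frac{\sqrt n}{2\pi}\int|\widehat w|^2M_n\,dt .$$
The weight $w_0(v)=e^{-v/2}1_{v\ge0}$ gives the normalized sum over $m\le x$, and $V(w_0)=V$.

**Theorem 2.** *Let $w$ be admissible. The limit $V(w)$ exists in probability and is almost surely positive. It has finite moments of every order $0<q<1$, and infinite mean.*

*Let $x\to\infty$, and let $\nu=\nu_x$ be families of level $Q=Q_x$ with $\beta:=\limsup\log x/\log Q<1$.*

*(i) For large $x$ and all $s\ge2$, we have $\nu(|S_x(w)|>s)\ll_w s^{-2}\log^3s$.*

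*(ii) With an absolute constant $C$,*
$$\limsup_{x\to\infty}\ \sup_{s\in\mathbb R}\Big|\nu\big(\Re S_x(w)\le s\big)-\mathbb P\big(\sqrt{V(w)}\,\Re\mathcal N\le s\big)\Big|\le C\sqrt\beta .$$

*(iii) If $\beta=0$, then $S_x(w)\to\sqrt{V(w)}\,\mathcal N$ in distribution, jointly with $(X(p))_p$. The absolute moments of order $2q\in(0,2)$ converge.*

*(iv) If $\beta<1/2$, then $\liminf\nu(|S_x(w)|>c_w)\ge1/4$ for some $c_w>0$.*

Taking $\nu=\mathbb P$ gives the limit law for Sato–Tate random multiplicative functions, and a new proof of the limit law of [GW]. No result about multiplicative chaos is assumed.

**What is not proved.** For $x=N^\beta$ with $\beta>0$ fixed, we determine the law only up to $O(\sqrt\beta)$. The lower bound omits $x=N^{1/2+o(1)}$, and we do not find its sharp dependence on $q$ as $q\to1$.

### 1.4. Method

The method of moments does not apply directly, because even the second moment of $S_x(w)$ diverges. We write the sum as a Perron integral and insert a cutoff restricting the growth of the partial Euler products. A generous cutoff changes nothing with high probability. We then tighten it, at a small cost in mean square. Both steps can be carried out inside the family.

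The tighter cutoff saves a factor $\exp(-c(\log\log x)^{1/10})$ pointwise. This beats every power of $\log\log x$ lost on the large primes. As a result, all moments of the modified integral converge, and they are conditionally Gaussian.

Barriers come from branching random walks (Bramson, Aïdékon–Shi), and entered this subject in [H1]. Tightening a barrier is familiar from critical Gaussian chaos, for example in work of Lacoin. Approximating barriers by Dirichlet polynomials follows Arguin–Bourgade–Radziwiłł and [H2]. As I recall, [H3] uses a Perron integral with a barrier to prove lower bounds.

## 2. Euler products and a ballot lemma

Put $\alpha=1/10$ and $\omega(t)=1+|\log|t||$. Let $\mathcal P_1=\{p:\log p\le e\}$, and $\mathcal P_j=\{p:e^{j-1}<\log p\le e^j\}$ for $j\ge2$. Let $\mathcal F_j$ be generated by the $\theta_p$ in the first $j$ blocks, and let $F_j$ be the product of $L_p$ over those blocks. We set $M_0=1$.

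With $\kappa=0$ in (U) and $\kappa=1$ in (ST), define
$$\eta_p(t)=\Re\Big(\frac{2X(p)}{p^{1/2+it}}+\frac{X(p)^2-2\kappa}{p^{1+2it}}\Big),\qquad \xi_j=2-\sum_{p\in\mathcal P_j}\eta_p,\qquad R_j=\xi_1+\dots+\xi_j .$$
Since $\log|L_p|^2=\eta_p+O(p^{-3/2})$, we have everywhere on $\Omega$
$$|F_j|^2\asymp e^{2j-R_j},\qquad M_j\asymp e^{j-R_j}. \tag{2}$$
The prime number theorem and partial summation give, for $1\le a\le b$,
$$\sum_{a<\log p\le b}\frac1{p^{1+it}}=\int_a^be^{-itv}\frac{dv}v+O\Big(\frac{1+|t|}a\Big)\ll\frac{|t|+|t|^{-1}}a. \tag{3}$$

Let $\mathbb P_t$ be the product measure obtained by weighting the $p$-th factor of $\mathbb P$ by $(1-1/p)|L_p(t)|^2$. Thus $\mathbb E_tH=\mathbb E[M_n(t)H]$ for $\mathcal F_n$-measurable $H$. The weight is $1+2\Re(X(p)p^{-1/2-it})+O(1/p)$, so
$$\mathbb E_t\eta_p(t)=\frac{2+\kappa\cos(2t\log p)}p+O(p^{-3/2}),\qquad \operatorname{Var}_t\eta_p(t)=\frac{2+2\kappa\cos(2t\log p)}p+O(p^{-3/2}).$$
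Under both $\mathbb P$ and $\mathbb P_t$, the variable $\eta_p(t)$ is $O(p^{-1/2})$ and has mean $O(1/p)$. Hoeffding's inequality gives, under either measure and uniformly in $j$ and $t$,
$$\mathbb E e^{s\xi_j(t)}\le e^{C(1+s^2)},\qquad \|\xi_j(t)\|_r\ll\sqrt r. \tag{4}$$

By (3) and the Berry–Esseen theorem, the $\mathbb P_t$-distribution function of $\xi_j(t)$ is within $O(\delta_j)$ of that of $N(0,2)$, where $\delta_j=\min(1,e^{\omega(t)-j})$. By (4), the $L^1$ distance between the two distribution functions is $O(\delta_j^{1/2})$. The quantile coupling therefore gives $\zeta_j\sim N(0,2)$ with $\mathbb E_t|\xi_j-\zeta_j|\ll\delta_j^{1/2}$. Interpolating with (4), we obtain
$$\sum_j\big(\mathbb E_t|\xi_j(t)-\zeta_j|^{10}\big)^{1/10}\ll\omega(t). \tag{5}$$

**Lemma 3.** *Let $\omega\ge1$. On any probability space, let $(\xi_j,\zeta_j)$ be independent pairs with $\zeta_j\sim N(0,2)$, $\|\xi_j\|_{20}\ll1$ and $\sum_j\|\xi_j-\zeta_j\|_{10}\ll\omega$. Put $R_j=\xi_1+\dots+\xi_j$ and $m_j=\mathbb ER_j$. For a boundary with $|b_j|\le\omega+j^\alpha$, let $\tau=\min\{j\ge1:R_j<b_j\}$. Then*
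$$\mathbb P(\tau>n)\ll\frac{\omega^3}{\sqrt n},\qquad \lim_{n\to\infty}\sqrt{\pi n}\,\mathbb P(\tau>n)=\mathcal U(b):=\mathbb E[m_\tau-R_\tau].$$
*If $b^{(l)}$ are such boundaries, and for each $j$ we have $b^{(l)}_j=b_j$ for all large $l$, then $\mathcal U(b^{(l)})\to\mathcal U(b)$.*

*Proof.* Interpolate the partial sums of the $\zeta_j$ by a Brownian motion. Outside an event of probability $O(1/n)$, we have $\sum|\xi_j-\zeta_j|\le\omega n^\alpha$, and the Brownian motion oscillates by at most $n^\alpha$ on each unit interval up to time $n$. Comparison with constant boundaries and the reflection principle give, for $0\le d\le n/2$ and $s\in\mathbb R$,
$$\mathbb P\big(s+R_j-R_d\ge b_j\text{ for }d<j\le n\big)=\frac{s_++O(\omega n^\alpha)}{\sqrt{\pi(n-d)}}+O\Big(\frac{s_+^3}{n^{3/2}}\Big). \tag{6}$$
In particular, $\mathbb P(\tau>n)\ll\omega n^{\alpha-1/2}$.

Let $\tau^*\ge\tau$ correspond to the boundary $-\omega-j^\alpha$. Since $3\alpha<1/2$, the last bound gives $\mathbb E(\tau^*)^{2\alpha}\ll\omega$. The variable $Y=\sup_j|\xi_j|j^{-\alpha}$ satisfies $\mathbb EY^{20}\ll\sum j^{-2}\ll1$. Considering the last step before the crossing, we get
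$$|R_\tau|\le\omega+(1+Y)(\tau^*)^\alpha .$$
This majorant does not depend on $b$ and has mean $O(\omega)$. Also $m_j\ll\omega$. Dominated convergence now proves the last assertion of the lemma.

By optional stopping,
$$\mathbb E[R_d-m_d;\tau>d]=\mathbb E[m_\tau-R_\tau;\tau\le d].$$
This is $O(\omega)$, and tends to $\mathcal U(b)$ as $d\to\infty$. For $n\ge4$, apply (6) with $d=\lfloor\sqrt n\rfloor$ and $s=R_d$. On $\{\tau>d\}$ we have $(R_d)_+=R_d-m_d+O(\omega n^\alpha)$. Hence
$$\sqrt{\pi(n-d)}\,\mathbb P(\tau>n)=\mathbb E[R_d-m_d;\tau>d]+O\Big(\omega^2n^\alpha d^{\alpha-1/2}+\frac{(\omega+\sqrt d)^3}n\Big).$$
The error is $O(\omega^3n^{-1/10})$. ∎

**Lemma 4.** *For $A,T\ge1$, let $\mathcal E(A,T)$ be the event that $R_j(t)<1-A-j^\alpha$ for some $1\le j\le n$ and $|t|\le T$. Then $\mathbb P(\mathcal E(A,T))\ll Te^{-A}$, uniformly in $n$.*

*Proof.* Let $H(t)=e^{j-R_j(t)/2}$. We have $\eta_p'\ll p^{-1/2}\log p$ and $\mathbb E_t\eta_p'(t)\ll p^{-1}\log p$, so $\mathbb E_tR_j'(t)^2\ll e^{2j}$. By (2), $\mathbb EH^2\ll e^j$ and $\mathbb EH'^2\ll e^{3j}$. On any unit interval,
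$$\sup H^2\le\int(2e^jH^2+e^{-j}H'^2)\,dt,$$
so $\mathbb E\sup H^2\ll e^{2j}$. By Markov's inequality, a violation at index $j$ has probability $O(Te^{-A-j^\alpha})$. Sum over $j$. ∎

## 3. Construction of the chaos

For $A\ge1$ and $1\le B\le\infty$, define
$$b_j=\max(-A-j^\alpha,\ j^\alpha-B),\qquad \mu_j(t)=\min_{1\le l\le j}(R_l(t)-b_l),\qquad \gamma(t)=\min\big(1,(1+\mu_n(t))_+\big),$$
with $\mu_0=\infty$. We add superscripts $A,B$ when needed. Note that $\gamma^{A,B}\le\gamma^{A,\infty}$. For bounded measurable $\phi\ge0$, put
$$V_n[\phi]=\sqrt n\int\phi M_n\,dt,\qquad V_n^{A,B}[\phi]=\sqrt n\int\phi M_n\gamma^2\,dt .$$
The definition of $\gamma$, together with (5) and Lemma 3, gives
$$\gamma^2=\int_0^11_{\mu_n\ge-a}\,2(1-a)\,da,\qquad \sqrt n\,\mathbb E_t\gamma(t)^2\ll(A+\omega(t))^3. \tag{7}$$
If $\phi$ is supported in a compact set $\mathcal C\subset\mathbb R\setminus\{0\}$, then (7), Lemma 3 and dominated convergence give
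$$\lim_{B\to\infty}\lim_{n\to\infty}\mathbb E\big[V_n^{A,\infty}[\phi]-V_n^{A,B}[\phi]\big]=0. \tag{8}$$

**Proposition 5.** *Fix such $\phi$ and $\mathcal C$, and fix finite $A,B$. Then $Y_n^{A,B}:=\int_{\mathcal C}M_n1_{\mu_n\ge-1}\,dt$ is bounded in every $L^r$, $r<\infty$. Moreover $V_n^{A,B}[\phi]$ converges in every such $L^r$, to a limit $V^{A,B}[\phi]$.*

*Proof.* Implied constants may depend on $A,B,\mathcal C,\phi,r$. We take $r\ge2$ to be a power of $2$.

*Step 1: a Poincaré inequality.* The law of $\theta_p$ satisfies $\operatorname{Var}f\le C\,\mathbb E|f'|^2$. In (ST) this is the spectral gap of the sphere $S^3$. The inequality tensorizes with the same constant. If $\mathbb Ef=0$ and $r\ge4$, applying it to $|f|^{r/2}$ gives
$$\|f\|_r^r\le\|f\|_{r/2}^r+Cr^2\|f\|_r^{r-2}\|\nabla f\|_r^2 .$$
By induction on $r$, every Lipschitz function of finitely many $\theta_p$ satisfies
$$\|f-\mathbb Ef\|_r\ll_r\|\nabla f\|_r, \tag{9}$$
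independently of the number of variables. Here $\nabla f$ is measured in the Euclidean norm.

*Step 2: one block of primes.* Let $Z=\int_{\mathcal C}M_j(t)\Phi_t(\xi_j(t))\,dt$, where the real functions $\Phi_t$ are $\mathcal F_{j-1}$-measurable and locally Lipschitz, and
$$|\Phi_t(s)|+|\Phi_t'(s)|\ll1_{\mu_{j-1}(t)\ge-1}\,(j+|R_{j-1}(t)|+|s|)^3. \tag{10}$$
We claim that
$$\|Z-\mathbb E[Z\mid\mathcal F_{j-1}]\|_r\ll e^{-j^\alpha/4}\|Y_{j-1}\|_r^{1/2}. \tag{11}$$

By mollification we may assume that $\Phi_t$ is $C^1$. Put $\Psi=1_{\mathcal C}M_j(\Phi_t-\Phi_t')$ and $\Psi^*=1_{\mathcal C}M_j(|\Phi_t|+|\Phi_t'|)$, with $\Phi_t,\Phi_t'$ evaluated at $\xi_j(t)$. For $p\in\mathcal P_j$, differentiation gives
$$\frac{\partial Z}{\partial\theta_p}=\frac2{\sqrt p}\Re\Big(\frac{dX(p)}{d\theta_p}\,\widehat\Psi(\log p)\Big)+O\Big(\frac1p\int\Psi^*\Big).$$
By Chebyshev's bound, the sum of $1/p$ over those $p\in\mathcal P_j$ with $\log p$ in a given unit interval is $O(e^{-j})$. By Plancherel,
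$$\sum_{a\in\mathbb Z}\sup_{[a,a+1]}|\widehat\Psi|^2\ll\int\big(|\widehat\Psi|^2+|\widehat\Psi\,'|^2\big)\ll\int\Psi^2 .$$
It follows that $\sum_{p\in\mathcal P_j}|\partial Z/\partial\theta_p|^2\ll e^{-j}\int(\Psi^*)^2$.

Apply (9) conditionally on $\mathcal F_{j-1}$, followed by Minkowski's inequality, (2) and (4). This gives
$$\mathbb E\big[|Z-\mathbb E[Z|\mathcal F_{j-1}]|^r\,\big|\,\mathcal F_{j-1}\big]^{2/r}\ll e^{-j}\int_{\mathcal C}M_{j-1}^2\,(j+|R_{j-1}|)^6\,1_{\mu_{j-1}\ge-1}\,dt .$$
On the support of the integrand, $R_{j-1}\ge(j-1)^\alpha-B-1$. There (2) gives $e^{-j}M_{j-1}(j+|R_{j-1}|)^6\ll e^{-j^\alpha/2}$. The right side is therefore $O(e^{-j^\alpha/2}Y_{j-1})$, which proves (11).

*Step 3: two applications.* First take $\Phi_t=1_{\mu_{j-1}(t)\ge-1}$. Then $Y_j\le Z$ and $\mathbb E[Z|\mathcal F_{j-1}]=Y_{j-1}$. Hence
$$\|Y_j\|_r\le\|Y_{j-1}\|_r+Ce^{-j^\alpha/4}\|Y_{j-1}\|_r^{1/2}.$$
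Since $\sum e^{-j^\alpha/4}<\infty$, the norms $\|Y_j\|_r$ are bounded.

Next, for $j\le n$, let $\Phi_t(s)$ be obtained from $\sqrt n\,\phi(t)\gamma(t)^2$ by setting $\xi_j=s$ and averaging $\xi_{j+1},\dots,\xi_n$ under $\mathbb P_t$. Then $Z=\mathbb E[V_n^{A,B}[\phi]\mid\mathcal F_j]$.

Both $\gamma^2$ and its derivative in $s$ are at most $2\cdot1_{\mu_n\ge-1}$. For $j\le n/2$, Lemma 3 applied to the walk after time $j$ therefore proves (10). For $j>n/2$, (10) holds because $\sqrt n\ll j$.

By (11), the $j$-th martingale difference of $V_n^{A,B}[\phi]$ has $L^r$ norm $O(e^{-j^\alpha/4})$, uniformly in $n$. For each fixed $j$, the variable $\mathbb E[V_n^{A,B}[\phi]\mid\mathcal F_j]$ converges boundedly as $n\to\infty$, by (7) and Lemma 3. Hence $V_n^{A,B}[\phi]$ is Cauchy in $L^r$. ∎

**Proposition 6.** *Let $\phi\ge0$ be bounded, with $0<\int\phi\,\omega^3<\infty$. Then $V_n[\phi]$ converges in probability to some $V[\phi]$, which is almost surely positive and has infinite mean. For $A\ge1$ and $s>0$,*
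$$\mathbb P(V[\phi]>s)\ll e^{-A}+\frac{A^3}s\int\phi\,\omega^3\,dt. \tag{12}$$
*If $\phi$ has compact support in $\mathbb R\setminus\{0\}$, then $V^{A,B}[\phi]\to V[\phi]$ in probability as $B\to\infty$ and then $A\to\infty$.*

*Proof.* Suppose first that $\phi$ has such a support. By Lemma 4, $V_n[\phi]=V_n^{A,\infty}[\phi]$ outside an event of probability $O_\phi(e^{-A})$. Together with (8) and Proposition 5, this proves convergence and the last assertion.

For general $\phi$, split the line into $|t|\le1$ and the sets $2^{l-1}<|t|\le2^l$ with $l\ge1$. Use the parameters $(A+l,\infty)$ on the $l$-th set. The exceptional events have total probability $\ll\sum_l2^le^{-A-l}\ll e^{-A}$. Markov's inequality and (7) then prove (12) for $V_n[\phi]$, uniformly in $n$. Apply this to the part of $\phi$ outside a large compact subset of $\mathbb R\setminus\{0\}$. This gives convergence in general, and hence (12).

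For the remaining claims we may again assume compact support. Under $\mathbb P_t$ we then have $m_j=O(1)$, so $\mathcal U(b^{A,\infty}-a)\ge A-O(1)$ for $0\le a\le1$. Thus
$$\mathbb EV[\phi]\ge\lim_{B\to\infty}\mathbb EV^{A,B}[\phi]\ge\frac{A-O(1)}{\sqrt\pi}\int\phi$$
for every $A$, and the mean is infinite.

Changing finitely many $\theta_p$ changes $M_n(t)$ by a factor bounded above and below, uniformly in $n$ and $t$. So $\{V[\phi]>0\}$ agrees with a tail event up to a null set. It has positive probability, hence probability one. ∎

## 4. Transfer to a family

From now on, $\nu$ and $\beta<1$ are as in Theorem 2. Put
$$n=\lfloor\log\log x-100\log\log\log x\rfloor,\qquad z=\exp(e^n),\qquad y=x^{1+1/n},\qquad \ell=2n^{30}.$$
Then $n\sim\log\log x$, $\log x\asymp n^{100}e^n$, and $z^{O(\ell)}=x^{o(1)}$.

Call a random variable **moderate** if its $L^r(\mathbb P)$ norm is at most $(\log x)^{O_r(1)}$ for every $r$. Call it **negligible** if that norm is $O_{r,C}((\log x)^{-C})$ for all $r$ and $C$. By Hölder's inequality, a moderate variable times a negligible one is negligible. For a moderate variable, it suffices to check negligibility at $r=2$.

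If $|c_m|\le1$ and $c_m$ is supported on $y$-smooth integers, then
$$\sum_mc_mX(m)m^{-1/2}\quad\text{is moderate.} \tag{13}$$
Indeed, all mixed moments of the $X(m)$ and their conjugates are nonnegative. For even $r$, the $r$-th absolute moment is therefore at most $\prod_{p\le y}\mathbb E|L_p(0)|^r=\prod_{p\le y}(1+O_r(1/p))$.

**Lemma 7.** *Fix an integer $K\ge1$ with $K\beta<1$. Let $H$ be a polynomial of degree $O(\ell)$ in the $X(p),\overline{X(p)}$ with $p\le z$. Let $U,U'\in\operatorname{span}\{X(m):m\le y^K\}$. If $H,U,U'$ are moderate, then for some $c>0$,*
$$\mathbb E_\nu[HU\overline{U'}]=\mathbb E[HU\overline{U'}]+O(x^{-c}).$$

*Proof.* Expand $H$ in the functions $X(a)\overline{X(b)}$ with $ab\le z^{O(\ell)}$, taking $(a,b)=1$ in (U) and $b=1$ in (ST). These are orthonormal, so there are $x^{o(1)}$ coefficients, each at most $\|H\|_2$. Apply (1) to $X(a)U$ and $X(b)U'$. They have length at most $x^{K+o(1)}$ and norm at most $x^{o(1)}$, whereas $Q\ge x^{K+2c}$ for some $c>0$. ∎

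**Lemma 8.** *For each $A,B$ there are real functions $G(t),P(t),\Delta(t)$ of the vector $(R_j(t))_{j\le n}$ such that $0\le G\le1$ and*
$$|G-\gamma|\le n^{-3}1_{-2<\mu_n<1}+e^{-n^2},\qquad |G-P|\le\Delta. \tag{14}$$
*Here $P$ and $\Delta$ are polynomials of degree at most $\ell$ in that vector, and $\Delta$ is negligible, uniformly in $t\in\mathbb R$, $A$ and $B$.*

*Proof.* Regard $\gamma$ as a function on $\mathbb R^n$. It is $1$-Lipschitz in the supremum norm. Let $G$ be its convolution, in each coordinate, with the probability density proportional to $(\sin v/v)^{2n^{10}}$. For large $n$ this density gives mass at most $e^{-n^3}$ to $|v|>n^{-3}$. This proves the first bound.

The Fourier transform of $G$ is supported in $[-2n^{10},2n^{10}]^n$. By Bernstein's inequality, its partial derivatives of order $\ell$ are bounded by $(2n^{10})^\ell$. Its Taylor polynomial $P$ of degree $\ell-1$ at the origin therefore satisfies
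$$|G-P|\le\Delta:=\frac{(2n^{10})^\ell}{\ell!}\Big(n\sum_{j\le n}R_j^2\Big)^{\ell/2}.$$
By (4), $\|\Delta\|_r\le(Cn^{12}\sqrt{r/\ell})^\ell\le e^{-\ell}$ for large $x$. ∎

In particular $P$ is moderate. As a function of $t$, it is a finite combination of exponentials $e^{ivt}$ with frequencies $|v|\le2\ell e^n\ll n^{-70}\log x$.

**Lemma 9.** *For $1\le A\le2n$ and $T\ge1$, we have $\nu(\mathcal E(A,T))\ll Te^{-A}$.*

*Proof.* In the proof of Lemma 4, put $u=j-R_j(t)/2$ and replace $H=e^u$ by $\widetilde H=\sum_{a\le\ell}u^a/a!$. The derivative $R_j'(t)$ is moderate by Hoeffding's inequality. By (4) and Taylor's theorem, $\widetilde H-H$ and its $t$-derivative are negligible.

The two mean square bounds in that proof thus hold for $\widetilde H$ under $\mathbb P$, and by Lemma 7 they hold under $\nu$. Finally, $\widetilde H$ increases with $u\ge0$, and $\widetilde H\ge e^u/2$ for $0\le u\le3n$. The threshold $j+(A+j^\alpha-1)/2$ lies in this range, so Markov's inequality applies as before. ∎

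## 5. Perron integrals with a barrier

Call a function $g$, possibly depending on $x$, **tame** if it is smooth and supported in $|t|\le n^{O(1)}$, and if $g$ and each of its derivatives are bounded independently of $x$. Define
$$D(t)=\sum_{m\le y}\frac{X(m)}{m^{1/2+it}},\qquad I_g(H)=\frac1{2\pi}\int g(t)x^{it}D(t)H(t)\,dt .$$
Suppose that $g$ is supported in $[-T,T]$. Outside $\mathcal E(A,T)$, (14) gives $|1-P^{A,\infty}|\le\Delta+e^{-n^2}$ on this interval. Applying Lemma 7 to $|D|^2(\Delta+e^{-n^2})^2$, we get
$$\mathbb E_\nu\big[|I_g(1)-I_g(P^{A,\infty})|^2;\ \mathcal E(A,T)^c\big]\ll(\log x)^{-1}. \tag{15}$$

**Lemma 10.** *Let $g$ be tame. Let $(G,P)$ be a pair from Lemma 8, or the difference of two such pairs. Put*
$$h(t)=\frac1{2\pi}g(t)x^{it}F_n(t)G(t),\qquad F^\sharp=\prod_{z<p\le y}L_p,\qquad J=\int hF^\sharp\,dt .$$
*Then the following three variables are negligible, uniformly in the barrier parameters:*
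$$I_g(P)-J,\qquad \widehat h(0),\qquad \mathbb E\big[|J|^2\mid\mathcal F_n\big]-\frac1{2\pi}\int|g|^2M_nG^2\,dt .$$
*Consequently,*
$$\mathbb E_\nu|I_g(P)|^2=\frac1{2\pi}\int|g(t)|^2\,\mathbb E_tG(t)^2\,dt+O\big((\log x)^{-1}\big). \tag{16}$$

*Proof.* Let $E(t)$ be an absolutely convergent random series in exponentials $e^{ivt}$ with $|v|\ge\Lambda$. Then for every integer $a\ge1$,
$$\Big\|\int gE\,dt\Big\|_r\ll_a n^{O(1)}\Lambda^{-a}\sup_t\|E(t)\|_r. \tag{17}$$
To see this, choose a Schwartz function $\psi$ whose Fourier transform is supported in $(-1,1)$ and equals $1$ near $0$. Put $\psi_\Lambda(t)=\Lambda\psi(\Lambda t)$. Then $\int(g*\psi_\Lambda)E=0$, while Taylor's theorem gives $\int|g-g*\psi_\Lambda|\ll_a\Lambda^{-a}\int|g^{(a)}|$. This proves (17).

The series $x^{it}(F_nF^\sharp-D)P$ is moderate by (13), and all its frequencies are at most $-(\log x)/(2n)$. So (17) and (14) show that $I_g(P)-J$ is negligible.

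Let $F^\flat$ be the part of the Dirichlet series $F_n$ with $m\le\sqrt x$. Rankin's trick gives
$$\|F_n-F^\flat\|_2^2\le x^{-1/(2\log z)}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}\ll e^{-n^2},$$
so $F_n-F^\flat$ is negligible. Put $h^\flat=(2\pi)^{-1}gx^{it}F^\flat P$. Then $\int|h-h^\flat|$ and $\int|h-h^\flat|^2$ are negligible.

Let $\mathcal I=[\frac13\log x,\log y]$. Every $v\notin\mathcal I$ is at distance $\gg(\log x+|v|)/n$ from the frequencies of $x^{it}F^\flat P$. By (17),
$$\|\widehat{h^\flat}(v)\|_r\ll_{r,C}(\log x+|v|)^{-C}\qquad(v\notin\mathcal I).$$
Hence $\widehat h(v)$ is negligible uniformly for $v\notin\mathcal I$, and in particular for $v=0$. Using Plancherel for $h-h^\flat$, we see that $\int_{\mathbb R\setminus\mathcal I}|\widehat h|^2$ is negligible too.

Let $b$ run over the integers whose prime factors all lie in $(z,y]$. Orthonormality gives
$$\mathbb E\big[|J|^2\mid\mathcal F_n\big]=\sum_b\frac{|\widehat h(\log b)|^2}b .$$
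The terms with $\log b\notin\mathcal I$ have negligible sum, since $\sum1/b\ll\log y$. Put $\Pi=\prod_{p\le z}(1-1/p)$. For $x^{1/3}\le u\le y$, the fundamental lemma of the sieve gives
$$\#\{b\le u\}=\Pi u+O\big(ue^{-\log u/(2\log z)}+\sqrt u\big)=\Pi u+O(ue^{-n^2}).$$
Both $\widehat h$ and its derivative are moderate. By partial summation and Plancherel, the sum over $b$ therefore equals, up to a negligible error,
$$\Pi\int_{\mathbb R}|\widehat h|^2=2\pi\Pi\int|h|^2=\frac1{2\pi}\int|g|^2M_nG^2 .$$

Taking expectations proves (16) for $\mathbb P$. To pass to $\nu$, apply Lemma 7 to $D(t)\overline{D(t')}P(t)P(t')$ and integrate. ∎

The next proposition is the central step.

**Proposition 11.** *Fix finite $A,B$ and $g\in C_c^\infty(\mathbb R\setminus\{0\})$. In model (ST), assume that $g(-t)=\overline{g(t)}$. Put*
$$Z_x=n^{1/4}I_g(P^{A,B}),\qquad V'=V^{A,B}\big[|g|^2/2\pi\big].$$
*Let $K\beta<1$ and $0\le k_1,k_2\le K$. For every fixed polynomial $H$ in the $X(p)$ and their conjugates,*
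$$\mathbb E_\nu\big[HZ_x^{k_1}\overline{Z_x}^{\,k_2}\big]\longrightarrow\mathbb E\big[H\,V'^{(k_1+k_2)/2}\big]\ \mathbb E\big[\mathcal N^{k_1}\overline{\mathcal N}^{\,k_2}\big].$$

*Proof.* Expand the powers as multiple integrals. By Lemma 7 we may replace $\nu$ by $\mathbb P$. By Lemma 10 we may then replace $Z_x$ by $n^{1/4}J$. Since $H$ is $\mathcal F_n$-measurable for large $x$, it suffices to find the $L^1$ limits of the moments of $n^{1/4}J$ conditional on $\mathcal F_n$.

Let $m=k_1+k_2$. Take signs $\sigma_1,\dots,\sigma_m$, of which $k_1$ are positive. For a complex number $u$, write $u^{[+]}=u$ and $u^{[-]}=\bar u$. Put
$$c_{jl}=\mathbb E\big[X(p)^{[\sigma_j]}X(p)^{[\sigma_l]}\big]=\mathbb E\big[\mathcal N^{[\sigma_j]}\mathcal N^{[\sigma_l]}\big]\in\{0,1\},$$
$$\mathcal K(t)=\prod_{z<p\le y}(1-p^{-1-it})^{-1}-1=\sum_{b>1}b^{-1-it}.$$
Since $\mathbb EX(p)=\mathbb EX(p^2)=0$, we have
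$$\mathbb E\prod_jL_p(t_j)^{[\sigma_j]}=1+\sum_{j<l}c_{jl}\,p^{-1-i(\sigma_jt_j+\sigma_lt_l)}+O_m(p^{-3/2}).$$
Multiplying over $z<p\le y$ gives
$$\mathbb E\prod_jF^\sharp(t_j)^{[\sigma_j]}=\big(1+O(z^{-1/2})\big)\prod_{j<l}\big(1+c_{jl}\mathcal K(\sigma_jt_j+\sigma_lt_l)\big). \tag{18}$$
Mertens' theorem bounds $\mathcal K$ by $O(\log y/\log z)$. By (3), $\mathcal K(t)\ll e^{-n}/|t|$ for $e^{-n}\le|t|\ll1$. Thus, for any fixed $T$,
$$\sup|\mathcal K|\ll n^{100},\qquad \int_{-T}^T|\mathcal K|\ll n^{100}e^{-n}. \tag{19}$$

Integrate (18) against $\prod_jh(t_j)^{[\sigma_j]}$. The error $O(z^{-1/2})$ contributes negligibly. Expanding the product over $j<l$ gives a sum over graphs on $m$ vertices, and each graph's integral factors over its connected components. There are three kinds of component.

*A single vertex* contributes $\widehat h(0)$ or its conjugate, which is negligible.

*A single edge $jl$* contributes $c_{jl}\sum_{b>1}|\widehat h(\log b)|^2/b$. In model (ST) this uses that $\widehat h$ is real, because $h(-t)=\overline{h(t)}$. Take $\mathcal C=\operatorname{supp}g$ and $Y=Y_n^{A+1,B+1}=\int_{\mathcal C}M_n1_{\mu_n\ge-2}\,dt$. By Lemma 10 and (14),
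$$\sqrt n\sum_{b>1}\frac{|\widehat h(\log b)|^2}b=V_n^{A,B}\big[|g|^2/2\pi\big]+O(n^{-5/2}Y)+\text{negligible}.$$
By Proposition 5, this tends to $V'$ in every $L^r$.

*A component with $d\ge3$ vertices* is bounded as follows. Choose a spanning tree, and bound the other edges by $\sup|\mathcal K|$. Use $\prod_j|h(t_j)|\le\sum_j|h(t_j)|^d$. In the $j$-th term, root the tree at $j$ and integrate out the leaves successively. By (19), the result is at most
$$n^{O_d(1)}e^{-(d-1)n}\int|h|^d .$$
If $\mu_n(t)\le-2$, then $G(t)\le e^{-n^2}$. Otherwise $R_n(t)\ge n^\alpha-B-2$, and (2) gives $|F_n(t)|\ll e^{n-n^\alpha/2}$. Since $|F_n|^2\asymp e^nM_n$, it follows that
$$\int|h|^d\ll e^{(d-2)(n-n^\alpha/2)}\,e^nY+\text{negligible}.$$
So the component is at most $n^{O_d(1)}e^{-n^\alpha/2}Y$ plus a negligible term. It tends to zero in every $L^r$, even after multiplication by $n^{d/4}$.

After multiplication by $n^{m/4}$, only perfect matchings survive, each edge $jl$ contributing $c_{jl}V'$. Wick's formula completes the proof. ∎

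## 6. Proof of Theorem 2

**Step 1: smoothing.** Put $v_m=\log(x/m)$. There is $c_1\in(0,1]$ such that, for all real $\delta$,
$$\sum_m\frac{|w(v_m)-w(v_m-\delta)|^2}m\ll|\delta|^{c_1}+\frac1x,\qquad \int|w(v)-w(v-\delta)|^2dv\ll|\delta|^{c_1}. \tag{20}$$
For $|\delta|\ge1$ this follows from the decay of $w$. For smaller $\delta$, use the decay where $|v|>c'\log(1/|\delta|)$, with $c'$ small. Use boundedness within $|\delta|$ of a jump, and the bound on $w'$ elsewhere.

By Plancherel, (20) implies $\int_{T\le|t|\le2T}|\widehat w|^2\ll T^{-c_1}$. Also $\widehat w$ and all its derivatives are bounded. Hence $\|\widehat w\|_*<\infty$, where
$$\|g\|_*^2=\int|g|^2\omega^5\,dt .$$
Proposition 6 now proves the assertions about $V(w)$. For the finiteness of its moments, take $A=\log s$ in (12).

Fix a smooth even $\rho$ with $1_{[-1,1]}\le\rho\le1_{[-2,2]}$, and let $\check\rho$ be its inverse Fourier transform. Put $T=n^{2/c_1}$. The function $g_T(t)=\widehat w(t)\rho(t/T)$ is tame, and
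$$I_{g_T}(1)=\sum_{m\le y}\frac{X(m)}{\sqrt m}\int w(v_m-u/T)\,\check\rho(u)\,du .$$
We have $\int\check\rho=1$ and $\sum_{m>x\log x}|w(v_m)|^2/m\ll(\log x)^{-c}$. So (1), (20) and Minkowski's inequality give
$$\mathbb E_\nu\big|(\log\log x)^{-1/4}S_x(w)-I_{g_T}(1)\big|^2\ll n^{-2}. \tag{21}$$

**Step 2: a tail bound.** For tame $g$, $1\le A\le n$ and $s>0$, we claim that
$$\nu\big(n^{1/4}|I_g(1)|>s\big)\ll e^{-A}+\frac{A^3\|g\|_*^2+o(1)}{s^2}, \tag{22}$$
with an absolute implied constant, and with $o(1)$ uniform in $A$ and $s$.

Put $g_0=g\rho$, and $g_l(t)=g(t)\big(\rho(t/2^l)-\rho(t/2^{l-1})\big)$ for $l\ge1$. These pieces sum to $g$ and are uniformly tame, and only $O(\log n)$ of them are nonzero. By Lemma 9, the union of the corresponding events $\mathcal E(A+l,2^{l+1})$ has measure $O(e^{-A})$. Outside this union, (15) lets us replace $I_g(1)$ by $\sum_lI_{g_l}(P^{A+l,\infty})$.

By (16), (14) and (7), the $L^2(\nu)$ norm of this sum, multiplied by $n^{1/4}$, is
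$$\ll A^{3/2}\sum_l\Big(\int|g_l|^2\omega^3\Big)^{1/2}+o(1)\ll A^{3/2}\|g\|_*+o(1).$$
Here we used $\omega\gg1+l$ on the support of $g_l$, and Cauchy–Schwarz. This proves (22).

For $2\le s\le e^{n/2}$, assertion (i) follows from (21) and (22) with $A=2\log s$. For larger $s$, it follows from $\mathbb E_\nu|S_x(w)|^2\ll\sqrt n$. In particular, $S_x(w)$ is tight.

**Step 3: approximation.** Given $\varepsilon>0$, we claim that there are $g,A,B$ as in Proposition 11 with
$$\limsup_{x\to\infty}\nu\big(|S_x(w)-Z_x|>\varepsilon\big)\le\varepsilon,\qquad \mathbb P\big(|V(w)-V'|>\varepsilon\big)\le\varepsilon. \tag{23}$$

First take $g=\widehat w\rho_0$, where $\rho_0\in C_c^\infty(\mathbb R\setminus\{0\})$ is even, takes values in $[0,1]$, and equals $1$ on a sufficiently large compact set. By (21) and (22), replacing $S_x(w)$ by $n^{1/4}I_g(1)$ causes an arbitrarily small error in probability. By (12), so does replacing $V(w)$ by $V[\phi]$, where $\phi=|g|^2/2\pi$.

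Next take $A$ large. Lemma 9 and (15) let us replace $I_g(1)$ by $I_g(P^{A,\infty})$.

Finally, $(\gamma^{A,\infty}-\gamma^{A,B})^2\le(\gamma^{A,\infty})^2-(\gamma^{A,B})^2$. Hence (16) and (14) give
$$\sqrt n\,\mathbb E_\nu\big|I_g(P^{A,\infty})-I_g(P^{A,B})\big|^2\le\mathbb E\big[V_n^{A,\infty}[\phi]-V_n^{A,B}[\phi]\big]+o(1).$$
By (8), this is arbitrarily small for large $B$. With the last assertion of Proposition 6, this proves (23).

**Step 4: passage to the limit.** Regard $X$ as the sequence $(X(p))_p$, which lies in a compact metric space. Pass to any subsequence along which $(X,S_x(w))$ converges in law, say to $(X,S)$. By Lemma 7, the limiting $X$ has the model law. For each $\varepsilon$, pass to a further subsequence along which $(X,S_x(w),Z_x)$ converges to $(X,S,Z)$. Then $|S-Z|\le\varepsilon$ with probability at least $1-\varepsilon$.

Let $K\beta<1$. Proposition 11 bounds the $2K$-th absolute moment of $Z_x$, so lower moments pass to the limit. Polynomials in $X$ and $\overline X$ are dense in the continuous functions. Therefore
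$$\mathbb E\big[Z^{k_1}\overline Z^{\,k_2}\mid X\big]=V'^{(k_1+k_2)/2}\,\mathbb E\big[\mathcal N^{k_1}\overline{\mathcal N}^{\,k_2}\big]\qquad(k_1,k_2\le K,\ k_1+k_2<2K). \tag{24}$$
Testing against nonnegative polynomials and using Fatou's lemma also gives
$$\mathbb E\big[|Z|^{2K}\mid X\big]\le V'^K\,\mathbb E|\mathcal N|^{2K}. \tag{25}$$

*Proof of (iii).* If $\beta=0$, then (24) holds for every $K$. Gaussian laws are determined by their moments, so $(X,Z)$ has the law of $(X,\sqrt{V'}\mathcal N)$. Letting $\varepsilon\to0$ identifies the law of $(X,S)$. Convergence of moments follows from the uniform integrability provided by (i).

*Proof of (ii).* We may assume $0<\beta<1/2$. Take $K$ maximal with $K\beta<1$, and put $d=\lfloor K/2\rfloor\asymp1/\beta$. Condition on $X$. If $V'=0$, then $Z=0$. Otherwise, $\Re Z$ rescaled to variance one has its first $2d$ moments Gaussian, by (24). Its characteristic function at $u$ thus differs from $e^{-u^2/2}$ by at most $2(u^2/2)^d/d!$.

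Esseen's smoothing inequality on $|u|\le\sqrt d/2$ bounds the difference of the distribution functions by $O(d^{-1/2})$. Average over $X$ and let $\varepsilon\to0$. The distribution functions of $\Re S$ and $\sqrt{V(w)}\,\Re\mathcal N$ then differ by $O(\sqrt\beta)$. The second is continuous, because $V(w)>0$. Monotonicity and a finite grid of continuity points now give (ii).

*Proof of (iv).* Take $K=2$. By (24), (25) and the Paley–Zygmund inequality, $|Z|^2\ge V'/10$ with probability at least $(9/10)^2/3=0.27$. Choose $v_0>0$ with $\mathbb P(V(w)\le v_0)<0.01$, and then take $\varepsilon$ small. It follows that $|S|>\sqrt{v_0}/10$ with probability at least $1/4$. This holds for every subsequential limit, which proves (iv). ∎

## 7. Proof of Theorem 1

By passing to subsequences, we may treat $x\le\sqrt N$ and $x>\sqrt N$ separately. In the first range, the assertions about partial sums are Theorem 2 with $w=w_0$. Part (c) follows from (i) and (iv).

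For the remaining assertions, write $a(m)=\lambda_f(m)$ or $\chi(m)$. We use the large sieve inequality
$$\mathbb E\Big|\sum_{M<m\le2M}c_ma(m)\Big|^2\ll\Big(1+\frac MN\Big)\sum|c_m|^2. \tag{26}$$
This is [HLW, Lemma 2.6] for eigenforms, and follows from orthogonality for characters.

The principal character has mass $O(1/N)$, and so do the oldforms. Indeed, the old space has bounded dimension, and is spanned by $f_0(\zeta)$ and $N^{k/2}f_0(N\zeta)$ for eigenforms $f_0$ of level one. These are asymptotically orthogonal, with squared norms $\asymp N$. By Hölder's inequality and (26), these exceptional members contribute $o(1)$ to each normalized $2q$-th moment. We may therefore work with newforms and primitive characters.

**The range $x>\sqrt N$.** Here $L=N/x$. We treat even and odd characters separately. For $W\in C_c^\infty(0,\infty)$, the Voronoi and Poisson summation formulas state that
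$$\frac1{\sqrt x}\sum_{m\ge1}a(m)W\Big(\frac mx\Big)=\frac{\epsilon_a}{\sqrt L}\sum_{m\ge1}\overline{a(m)}\,W^*\Big(\frac mL\Big),\qquad W^*(v)=\int_0^\infty W(u)\mathcal J(uv)\,du. \tag{27}$$
Here $|\epsilon_a|=1$. The kernel $\mathcal J(v)$ is $2\pi J_{k-1}(4\pi\sqrt v)$ for newforms, $2\cos2\pi v$ for even characters, and $2\sin2\pi v$ for odd characters. In each case $W\mapsto W^*$ is unitary on $L^2(0,\infty)$. On Mellin transforms at $1/2+it$, it acts by $t\mapsto-t$ followed by multiplication by a unimodular function.

Let $W=1_{(0,1]}$ and $\delta=1/\log\log L$. Choose a smooth $W_\delta$ with $1_{[2\delta,1-\delta]}\le W_\delta\le1_{[\delta,1]}$ and $W_\delta^{(j)}\ll_j\delta^{-j}$. Apply (27) to $W_\delta$. Each of the following three changes has mean square $O(\delta)$.

1. On the left, replace $W_\delta$ by $W$. This follows from (26), applied dyadically.
2. On the right, discard $m>L\log L$. Integration by parts gives $W_\delta^*(v)\ll_j(\delta^2v)^{-j}$, and (26) applies again.
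3. In the remaining terms on the right, replace $W_\delta^*$ by $W^*$. Both functions are uniformly bounded and uniformly Hölder continuous of exponent $1/2$. By (1) and unitarity, the mean square error is
$$\ll\frac1L\sum_{m\le L\log L}\Big|(W^*-W_\delta^*)\Big(\frac mL\Big)\Big|^2\ll\int|W-W_\delta|^2+\frac{\log L}{\sqrt L}\ll\delta .$$

Put $w^*(v)=e^{-v/2}W^*(e^{-v})$. Since $\delta\sqrt{\log\log L}\to0$, we have shown that
$$(\log\log L)^{1/4}x^{-1/2}|\Sigma(x)|=|S_L(w^*)|+o(1)$$
in mean square on the primitive members.

Now $W^*(v)=v^{-1}\int_0^v\mathcal J\ll\min(1,v^{-3/4})$, and $v(W^*)'(v)=\mathcal J(v)-W^*(v)\ll1$. Thus $w^*$ is admissible. The action on Mellin transforms gives $|\widehat{w^*}(t)|^2=(1/4+t^2)^{-1}$, so $V(w^*)=V$. Theorem 2, applied at length $L$, proves (b) and (c).

**Values of the eigenform.** Take $w(v)=e^{-kv/2}\exp(-2\pi e^{-v})$. This weight is admissible, and $\widehat w(t)=(2\pi)^{-k/2-it}\Gamma(k/2+it)$. For a newform and $x\le\sqrt N$, Deligne's bound shows that
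$$(\log\log x)^{1/4}x^{-k/2}f(i/x)=S_x(w)+o(1)$$
uniformly in $f$. By the Fricke involution, $x^{-k/2}|f(i/x)|$ is invariant under $x\mapsto N/x$. The last assertion of Theorem 1 therefore follows from Theorem 2. ∎

## References

* [GW] O. Gorodetsky and M. D. Wong, *On the limiting distribution of sums of random multiplicative functions*, preprint, 2025.
* [H1] A. J. Harper, *Moments of random multiplicative functions, I*, Forum Math. Pi 8 (2020).
* [H2] A. J. Harper, *The typical size of character and zeta sums is $o(\sqrt x)$*, preprint, 2023.
* [H3] A. J. Harper, *Lower bounds for low moments of character sums, I*, preprint, 2026.
* [HLW] J. Hamdan, S.-K. Leung and M. D. Wong, *Low moments of Hecke eigenvalue sums*, preprint, September 2026.
* [SW] E. Saksman and C. Webb, *The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line*, Ann. Probab. 48 (2020).
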